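# Learning a Gaussian with unknown covariance under mean-shift contamination: optimal rates and computational thresholds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give polynomial-time consistent estimators for a high-dimensional Gaussian with unknown mean and unknown covariance under mean-shift contamination. This answers a question of Diakonikolas, Iakovidis, Kane and Pittas. When the contamination rate $\alpha$ is below an absolute constant and $n\ge(d/\alpha)^{2.01}$, the errors are $O(\alpha/\sqrt{\log n})$ for the mean and $O(\alpha/\log n)$ for the covariance in relative Frobenius norm. Both rates are optimal already for $d=1$. For general $\alpha<1/2$, the exponent of $d$ in our sample bound is $2$, $4$ or $6$, with jumps at $\alpha=1/3$ and $\alpha=7/15$. Statistical query and low-degree lower bounds match these exponents and jump points.

## 1. Introduction

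We observe independent copies of

$$X=Z+G\in\mathbb R^d,\qquad G\sim\mathcal N(0,\Sigma)\text{ independent of }Z,\qquad \Pr[Z\ne\mu]\le\alpha<\tfrac12. \tag{1}$$

The bound $\alpha$ is known. The vector $\mu$, the matrix $\Sigma\succ0$ and the law of $Z$ are unknown. This is mean-shift contamination, also called Efron's Gaussian two-groups model. We measure the errors by

$$\mathrm{err}_\mu=\|\Sigma^{-1/2}(\hat\mu-\mu)\|,\qquad \mathrm{err}_\Sigma=\|\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-I\|_F .$$

The total variation distance between $\mathcal N(\hat\mu,\hat\Sigma)$ and $\mathcal N(\mu,\Sigma)$ is $O(\mathrm{err}_\mu+\mathrm{err}_\Sigma)$.

### Previous results

* **One dimension.** For $n^{-1/2}<\alpha\le1/4$, Kotekal and Gao [KG] proved that the minimax rates are $\alpha/\sqrt{\log(e\alpha^2n)}$ for the mean and $\alpha/\log(e\alpha^2n)$ for the variance. The variance rate for small $\alpha$ goes back to [CCNT].
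* **Known covariance.** For $\alpha\le0.49$, Diakonikolas, Iakovidis, Kane and Pittas [DIKP] obtained $\mathrm{err}_\mu\le\varepsilon$ from $\tilde O(d/\varepsilon^{2+o(1)}+2^{O(1/\varepsilon^2)})$ samples in sample-polynomial time. Their first open problem asks for an efficient algorithm when $\Sigma$ is unknown. The later papers [KKLZ, DIKL] treat other base distributions, but estimate only the location.
* **Unknown covariance.** Algorithms for arbitrary outliers achieve error $O(\alpha\log(1/\alpha))$ for small $\alpha$ [DKK+]. This bound does not tend to zero with $n$. I know of no earlier polynomial-time consistent estimator for (1).

### New results

**Theorem 1 (optimal rates in polynomial time).** There are absolute constants $\alpha_0,C>0$ with the following property. For $\alpha\le\alpha_0$ and $\ell\ge1$, an algorithm using

$$n=(d/\alpha)^2\log^C(d/\alpha)\,e^{C\ell}$$

samples and $\mathrm{poly}(n)$ time achieves, with probability at least $0.7$,

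$$\mathrm{err}_\mu\le\alpha/\sqrt\ell,\qquad \mathrm{err}_\Sigma\le\alpha/\ell .$$

In particular, for $\varepsilon\le\alpha$, the Gaussian is learned to total variation $\varepsilon$ from $\tilde O(d^2/\alpha^2)\,2^{O(\alpha^2/\varepsilon^2)}$ samples. For $n\ge(d/\alpha)^{2.01}$, both errors match the one-dimensional lower bounds of [KG] up to constants. Order $d^2/\alpha^2$ samples are needed for $\mathrm{err}_\Sigma\le\alpha$ even without outliers. To my knowledge, the dimension-free Frobenius rate is new even for estimators with unlimited running time.

Larger $\alpha$ is governed by the numbers

$$w_j=\frac{2\cdot4\cdots(2j)}{3\cdot5\cdots(2j+1)},\qquad w_0=1,\quad w_1=\tfrac23,\quad w_2=\tfrac8{15},\quad w_3=\tfrac{16}{35}.$$

**Theorem 2 (every $\alpha<1/2$).** Fix $\alpha<1/2$, $\gamma>0$ and $j\ge1$ with $1-\alpha>w_j$. Suppose $\kappa^{-1}I\preceq\Sigma\preceq\kappa I$ and $\|\mu\|\le\kappa$ for a known $\kappa\ge2$. There is an algorithm that achieves $\mathrm{err}_\mu\le\varepsilon$ with probability at least $0.7$ from

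$$O(d^{2j+\gamma})+\mathrm{polylog}\,\kappa+2^{O(1/\varepsilon^2)}$$

samples, in time $\mathrm{poly}(d,\log\kappa)+2^{\mathrm{poly}(1/\varepsilon)}$. With $2^{\mathrm{poly}(1/\varepsilon)}$ in place of $2^{O(1/\varepsilon^2)}$ in the sample bound, it also achieves $\mathrm{err}_\Sigma\le\varepsilon$.

A statistical query (SQ) algorithm receives expectations of functions $\mathbb R^d\to[-1,1]$ up to a tolerance $\tau$. This models the use of $\tau^{-2}$ samples.

**Theorem 3 (lower bounds).** Fix $\alpha<1/2$ and $j\ge1$ with $1-\alpha<w_{j-1}$. There are $\varepsilon_0>0$ and, for each unit vector $v$, a law $P_v$ of the form (1) with $\mu=\varepsilon_0v$ and $\Sigma=I-vv^\top/2$, such that the following holds. For every $\gamma>0$ there is $c>0$ such that, for large $d$ and uniformly random $v$:

1. An SQ algorithm of tolerance $d^{-j+\gamma}$ needs $2^{d^c}$ queries to distinguish $P_v$ from $\mathcal N(0,I)$.
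2. For $n\le d^{2j-\gamma}$, the means under the two hypotheses of any polynomial of degree at most $d^c$ in $n$ samples differ by $o(1)$ times its standard deviation under $\mathcal N(0,I)$.

An estimator with $\mathrm{err}_\mu<\varepsilon_0/2$ solves this testing problem. So, for small constant error, the upper and lower bounds give the same exponent of $d$, up to $\gamma$:

| Contamination rate | $0<\alpha<1/3$ | $1/3<\alpha<7/15$ | $7/15<\alpha<1/2$ |
|---|---|---|---|
| Exponent | $2$ | $4$ | $6$ |

On these instances an exponential-time search over a net finds the mean from $O(d)$ samples. Unknown covariance therefore creates an information–computation gap, in these two models, that is absent in [DIKP].

**What is not proved.** For $\alpha>\alpha_0$, the running time is polynomial in $d$ with a fixed exponent, but it is not polynomial in $2^{1/\varepsilon^2}$. The exponents at exactly $\alpha=1/3$ and $\alpha=7/15$ remain open.

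**Fixed shifts.** In [DIKP] the $i$th point has its own shift $z_i$, fixed in advance. Drawing $n$ points with replacement from $100n^2$ such points gives a sample from (1), up to total variation $0.01$. Our algorithms therefore apply to that model with the sample size squared.

**Methods.** For Theorem 1 we show that certain quadratic outlier filters can be evaluated on the *deconvolved* distribution, at a cost whose exponential factor does not depend on $d$. Robust estimation on that distribution halves the error, which permits further deconvolution. For Theorem 2 we build a filter that varies so slowly that it nearly preserves the form (1). It confines all non-Gaussian moments to a subspace of bounded dimension.

## 2. Tools

Running times count operations on reals, including elementary functions, eigendecompositions and Gaussian draws. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_p$ is the Schatten norm. A *unit* matrix is a symmetric matrix of Frobenius norm $1$. The letter $h$ denotes an independent standard Gaussian scalar or vector.

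Each adaptive step uses fresh samples. The cost of each estimate is logarithmic in its inverse failure probability, and we leave the union bounds implicit.

**(G1) Hypercontractivity.** For polynomials of bounded degree in a Gaussian vector, the $L^q$ norms with $1\le q\le8$ agree up to dimension-free constants.

**(G2)** Let $\xi$ be a real quadratic polynomial in a centered Gaussian vector. If its quadratic part has standard deviation at most $1/4$, then $\mathbb Ee^\xi\le\exp(\mathbb E\xi+\operatorname{Var}\xi)$. This follows by diagonalizing.

**(G3) Bargmann isometry.** Let $F(y)=e^{-y^\top Ny}q(y)$, where $q$ is a real polynomial and $\sigma^2\|N\|$ is at most a small constant. Put $\tilde F(x)=\mathbb EF(x+\mathrm i\sigma h)$ and $\zeta=(h_1+\mathrm ih_2)/\sqrt2$. Then

$$\mathbb E\tilde F(y+\sigma h)=F(y),\qquad \mathbb E\tilde F(y+\sigma h)^2=\mathbb E|F(y+\sigma\zeta)|^2 .$$

Indeed, the Taylor monomials of $F$ at $y$ become Hermite polynomials, and both second moments equal $\sum_m\sigma^{2|m|}(\partial^mF(y))^2/m!$. If $q$ has bounded degree, $\tilde F(x)$ is an explicit Gaussian integral, computable in $\mathrm{poly}(d)$ time.

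**(M1) Matrix means [Mi].** Let $S$ be a random symmetric $D\times D$ matrix with a known bound $\|\mathbb ES^2\|\le v$. From $O(v\tau^{-2}\log(2D/\beta))$ copies one can compute $\mathbb ES$ to operator-norm error $\tau$, in polynomial time and with probability $1-\beta$. By symmetric dilation, the same holds for vectors with $\mathbb E\|S\|^2\le v$.

**(M2) Matrix multiplicative weights [AK].** Let $0\preceq S_t\preceq I_D$, and let $P_t\propto\exp(\sum_{t'<t}S_{t'})$ have trace $1$. Then

$$\Big\|\sum_tS_t\Big\|\le2\sum_t\langle P_t,S_t\rangle+\log D.$$

This follows from the Golden–Thompson inequality and $e^{S_t}\preceq I+2S_t$.

## 3. Proof of Theorem 1

All constants in this section are absolute.

**Proposition 4.** Suppose $\alpha\le\alpha_0$, $\delta\le1/2$, $\|\Sigma-I\|_F\le\delta$ and $\|\mu\|^2\le\delta$. From $\tilde O(d^2/\alpha^2)e^{C\alpha/\delta}$ samples, in sample-polynomial time, one can find estimates with

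$$\|\hat\Sigma-\Sigma\|_F\le\delta/10,\qquad\|\hat\mu-\mu\|\le C\sqrt{\alpha\delta}.$$

**Proof of Theorem 1 from Proposition 4.** We start with [DKK+, Theorems 3.2 and 3.3]. For a small constant corruption rate $\beta$, these give two polynomial-time algorithms, each using $\tilde O(d^2)$ samples and succeeding with probability $0.9$. One finds the covariance of a centered Gaussian with $\mathrm{err}_\Sigma=O(\beta\log(1/\beta))$. The other finds the mean of a distribution of bounded covariance within $O(\sqrt\beta)$.

Apply the first to the differences $(X-X')/\sqrt2$, whiten, apply the second, and recenter. The hypotheses of Proposition 4 now hold with $\delta=1/2$.

Apply the proposition and replace $X$ by $\hat\Sigma^{-1/2}(X-\hat\mu)$. Since $\hat\Sigma\succeq0.45I$ and $\alpha_0$ is small, the hypotheses now hold with $\delta/2$. Repeat until $\delta$ is a small constant multiple of $\alpha/\ell$, and apply the proposition once more. This takes $O(\log(\ell/\alpha))$ rounds. Both errors are affine invariant, so the theorem follows. ∎

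To prove the proposition, divide the data by $\sqrt\delta$, keeping the names $X,Z,\mu$. Then

$$X=Y+\sigma h,\qquad Y=Z+g,\qquad g\sim\mathcal N(0,\Gamma),$$

where $\sigma^2=1/\delta-1\ge1$ and $\Gamma=I+(\Sigma-I)/\delta$. We have $\|\mu\|\le1$ and $\|\Gamma-I\|_F\le1$, so $0\preceq\Gamma\preceq2I$. We must find $\Gamma$ within $1/10$ and $\mu$ within $C\sqrt\alpha$.

The vector $Y$ is not observed. Put $W=YY^\top-I$, and write $\mathbb E_z$ for expectation given $Z=z$. For symmetric $A$,

$$|\mathbb E_z\langle A,W\rangle-z^\top Az|\le\|A\|_F,\qquad \operatorname{Var}_z\langle A,W\rangle\le8\|Az\|^2+8\|A\|_F^2. \tag{2}$$

### 3.1 A weight function

Gaussian reweighting is used in [DIKP]. Chebyshev polynomials of exponentials are used in [CDRV] for one-sided contamination on the line. We combine the two ideas.

**Lemma 5.** For each integer $L\ge1$ there is a function $\phi(u)=\sum_{l=1}^{5L}c_le^{-lu/L^2}$ with $\sum|c_l|\le e^{CL}$ and $\phi(0)=1$ such that

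1. $\phi(u)\ge e^{-u/L^2}/(2L^{10})$ and $-50\le\phi'(u)/\phi(u)\le0$ for all real $u$;
2. $\phi(u)\le C(1+u)^{-4}$ for $u\ge0$.

*Proof.* Let $\mathsf T_m$ be the Chebyshev polynomials, and consider the Fejér polynomial

$$J(y)=\frac{1-\mathsf T_L(y)}{L^2(1-y)}=\frac1{L^2}\sum_{l,m=1}^L\mathsf T_{|l-m|}(y).$$

It is nonnegative for $y\ge0$. On $[0,1)$ it satisfies

$$1-L^2(1-y)\le J(y)\le\min\Big\{1,\frac2{L^2(1-y)}\Big\}.$$

Let $P_0(y)=\int_0^y(J^5+L^{-10})$. Then $1/(6L^2)\le P_0(1)\le2$. Set $P=P_0/P_0(1)$ and $\phi(u)=P(e^{-u/L^2})$.

The polynomial $P$ has degree at most $5L$, vanishes at $0$, and is bounded by $1$ on $[0,1]$. This gives the coefficient bound. It is increasing on $[0,\infty)$, and $P(y)\ge y/(2L^{10})$. Markov's polynomial inequality on $[0,y]$ gives $yP'(y)\le50L^2P(y)$. This proves item 1.

For $0<y<1$,

$$P(y)\le CL^{-8}\int_0^y(1-t)^{-5}dt\le \frac{Cy}{L^8(1-y)^4}\le\frac C{(L^2\log(1/y))^4}.$$

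Together with $P\le1$, this proves item 2. ∎

### 3.2 Weighted moments

For $M\succeq0$ define

$$\phi_M=\phi(\langle M,W\rangle),\qquad T(M)=\mathbb E[\phi_M\,W\otimes W],\qquad R(M)=\sup_{A\text{ unit}}\mathbb E[\phi(Z^\top MZ)(Z^\top AZ)^2].$$

Here $T(M)$ is a positive semidefinite operator on symmetric matrices. The function $R$ is nonincreasing in the semidefinite order. Our aim is to find $M$ of norm $O(\alpha)$ for which $R(M/2)$ is a small multiple of $1/\alpha$.

For unit $A$, the matrix $A^2$ is a convex combination of matrices $vv^\top$ with $\|v\|=1$. By Cauchy–Schwarz,

$$\mathbb E[\phi(Z^\top MZ)\|AZ\|^2]\le R(M)^{1/2}. \tag{3}$$

**Lemma 6.** There is $r_0\in(0,1)$ such that the following holds when $M\succeq0$ and $\|M\|_F\le r_0$. Condition on $Z=z$ and put $u=z^\top Mz$. Then:

* (a) $\|\phi_M\|_{L^2}\le C\phi(u/2)$.
* (b) $\mathbb E_z[\phi_M\langle A,W\rangle^2]\ge c\,\phi(2u)\,\mathbb E_z\langle A,W\rangle^2$.
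* (c) If $z=\mu$, then $\|\phi_M-1\|_{L^2}\le C\|M\|_F$.

*Proof.* Put $r=\|M\|_F$ and write $\langle M,W\rangle=u+\xi$. By (2), $|\mathbb E\xi|\le r$ and $\operatorname{Var}\xi\le8ru+8r^2$.

(a) Lemma 5 gives $\phi(u+\xi)\le\phi(u/2)(1+e^{-50(\xi+u/2)})$. By (G2), for small $r_0$,

$$\mathbb Ee^{-100\xi-50u}\le e^{Cr(1+u)-50u}\le C.$$

(b) The event $\xi>1+u$ has probability at most $Cr$. By Cauchy–Schwarz and (G1), it carries at most half of $\mathbb E_z\langle A,W\rangle^2$. Outside this event, $\phi_M\ge e^{-50}\phi(2u)$.

(c) Here $u\le r$. Use $|\phi(t)-1|\le50|t|e^{50|t|}$ with (G1) and (G2). ∎

Part (a), together with (2) and (G1), gives

$$\mathbb E_z[\phi_M\langle A,W\rangle^2]\le C\phi(u/2)\big((z^\top Az)^2+\|Az\|^2+\|A\|_F^2\big). \tag{4}$$

By (3) and (4), $\|T(M)\|\le C(R(M/2)+1)$. Conversely, if $0\preceq M_1\preceq\dots\preceq M_{t_0}$ have Frobenius norms at most $r_0$, then (b) and (2) give

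$$R(2M_{t_0})\le C\Big(1+\Big\|\frac1{t_0}\sum_tT(M_t)\Big\|\Big). \tag{5}$$

The next lemma is the deconvolution step.

**Lemma 7.** Suppose $L\ge C\sigma^2\|M\|_F$ for a large enough $C$. Suppose also that $M\succeq\lambda I/\sqrt d$ and $R(M/2)\le\rho$. Put $\Omega=d/\lambda^2+\sigma^4d^2$. From one sample $X$ one can compute an unbiased estimator $S$ of $T(M)$ with

$$\|\mathbb ES^2\|\le e^{CL}(\rho+\sigma^4)\,\Omega .$$

One can also compute unbiased estimators of $\mathbb E[\phi_MW]$ and $\mathbb E[\phi_MY]$, with expected squared norms at most $e^{CL}\Omega$ and $e^{CL}\sqrt\Omega$ respectively.

*Proof.* At the cost of a factor $e^{CL}$, we may replace $\phi_M$ by a single exponential $e^{-\langle N,W\rangle}$, where $N=lM/L^2$ and $1\le l\le5L$. Then $\sigma^2\|N\|_F$ is at most a small constant.

For a polynomial $q$, (G3) gives an unbiased estimator of $\mathbb E[e^{-\langle N,W\rangle}q(Y)]$ that is linear in $q$. Its second moment is

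$$\mathbb E|e^{-\langle N,W'\rangle}q(Y')|^2,\qquad Y'=Y+\sigma\zeta,\quad W'=Y'Y'^\top-I.$$

There is no complex conjugation in $W'$.

Condition on $Z=z$ and put $u=z^\top Mz$. Since $\mathbb E\zeta\zeta^\top=0$, the variable $\langle A,W'\rangle$ has the same mean as $\langle A,W\rangle$. Its linear and quadratic parts have variances $O(\sigma^2\|Az\|^2)$ and $O(\sigma^4\|A\|_F^2)$. Apply (G2) to $-4\operatorname{Re}\langle N,W'\rangle$, using $\|Nz\|^2\le\|N\|z^\top Nz$. This yields

$$\|e^{-\langle N,W'\rangle}\|_{L^4}^2\le Ce^{-z^\top Nz}\le Ce^{-u/L^2}\le CL^{20}\phi(u/2)^2 .$$

For unit $A$, (G1) gives $\|\langle A,W'\rangle\|_{L^8}^2\le Cm_A(z)$, where

$$m_A(z)=(z^\top Az)^2+\sigma^2\|Az\|^2+\sigma^4.$$

Let $B$ range over an orthonormal basis of symmetric matrices. Then $\sum_Bm_B(z)\le C(\|z\|^4+\sigma^4d^2)$. Since $u\ge\lambda\|z\|^2/\sqrt d$, Lemma 5 gives

$$\phi(u/2)\|z\|^4\le Cd/\lambda^2. \tag{6}$$

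Take $q=\langle A,W\rangle\langle B,W\rangle$, apply Hölder's inequality, and sum over $B$. Using (6) and then (3),

$$\mathbb E\|SA\|_F^2\le e^{CL}\Omega\;\mathbb E[\phi(Z^\top MZ/2)\,m_A(Z)]\le e^{CL}\Omega\,(\rho+\sigma^2\sqrt\rho+\sigma^4).$$

For the other two claims, take $q=\langle B,W\rangle$ or $q=Y_i$ and sum in the same way. ∎

### 3.3 Finding the weight

Matrix multiplicative weights, used for robust estimation in [DHL], produces filters that are sums of squares of quadratic forms. We can deconvolve only functions of a single quadratic form. The following inequality closes this gap.

**Lemma 8.** For symmetric matrices $A_i$ and any $z$,

$$\sum_i(z^\top A_iz)^2\le\Big(z^\top\big(\textstyle\sum_iA_i^2\big)^{1/2}z\Big)^2 .$$

*Proof.* By appending a small multiple of $I$ and taking a limit, assume $K=(\sum A_i^2)^{1/2}$ is invertible. Put $B_i=K^{-1/2}A_iK^{-1/2}$ and $\Phi(S)=\sum B_iSB_i$.

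The map $\Phi$ preserves the semidefinite order and fixes $K\succ0$. Hence its iterates are bounded on symmetric matrices. It is self-adjoint, so its norm is at most $1$. With $y=K^{1/2}z$, the left side of the claim equals $\langle yy^\top,\Phi(yy^\top)\rangle\le\|y\|^4$. ∎

**Lemma 9.** Let $C_1$ be a large constant. Suppose $R(M/2)\le\rho$ and $\rho\ge C_1$. Put $s=C_1\sqrt{\alpha/\rho}$, and suppose $\|M\|_F+s\le r_0$. Then one can find $M'$ with

$$M'\succeq4M,\qquad\|M'\|_F\le4(\|M\|_F+s),\qquad R(M'/2)\le\rho/100 .$$

This uses $O(\log 2d)$ estimates of operators $T(M_t)$ to error $\Theta(\rho)$, where $M_t\succeq M$ and $\|M_t\|_F\le\|M\|_F+s$.

*Proof.* For all such $M_t$ we have $\|T(M_t)\|+\rho\le C_0\rho$, with $C_0$ independent of $C_1$. For $t=1,\dots,t_0=\lceil C_1\log2d\rceil$, do the following.

1. Let $P_t\propto\exp\big(\sum_{t'<t}\hat T_{t'}/(C_0\rho)\big)$ have trace $1$.
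2. Write $P_t=\sum_iA_{ti}\otimes A_{ti}$ and put $Q_t=\sum_iA_{ti}^2$. Then $\operatorname{tr}Q_t=1$.
3. Set $M_t=M+s\big(t_0^{-1}\sum_{t'\le t}Q_{t'}\big)^{1/2}$.
4. Compute a positive semidefinite $\hat T_t$ within $\rho/C_1$ of $T(M_t)$.

Then $\|M_t-M\|_F\le s$. The $M_t$ increase with $t$, because the matrix square root is monotone.

Fix $z$. Put $u_t=z^\top M_tz$, $p_t=\sum_i(z^\top A_{ti}z)^2$ and $q_t=z^\top Q_tz$. Lemma 8, and the inequality $Q^{1/2}\succeq Q$ for $0\preceq Q\preceq I$, give

$$u_t^2\ge\frac{s^2}{t_0}\sum_{t'\le t}p_{t'},\qquad u_t\ge\frac s{t_0}\sum_{t'\le t}q_{t'} .$$

For nonnegative numbers $x_t$, telescoping gives $\sum_tx_t/(1+x_1+\dots+x_t)^2\le1$. Since $\phi(u/2)\le C(1+u)^{-4}$ and $s\le1$, we obtain

$$\frac1{t_0}\sum_t\phi(u_t/2)(p_t+q_t)\le C/s^2 .$$

Use this bound for $z\ne\mu$, and use $p_t,q_t\le1$ for $z=\mu$. By (4),

$$\frac1{t_0}\sum_t\langle P_t,T(M_t)\rangle\le C(1+\alpha/s^2).$$

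Now (M2) gives

$$\Big\|\frac1{t_0}\sum_tT(M_t)\Big\|\le C\Big(1+\frac\alpha{s^2}+\frac\rho{C_1}+\frac{\rho\log2d}{t_0}\Big)\le\frac{C'\rho}{C_1},$$

with $C'$ independent of $C_1$. By (5), the matrix $M'=4M_{t_0}$ works when $C_1$ is large. ∎

### 3.4 Proof of Proposition 4

Choose a small constant $c_1$, and then choose $\alpha_0$ small in terms of $c_1$ and $C_1$. Put

$$\rho_m=100^mc_1/\alpha,\qquad s_m=C_1\sqrt{\alpha/\rho_m},\qquad r=\alpha+s_0=O(\alpha),\qquad L=\lceil C\sigma^2r\rceil .$$

Then $L=O(1+\alpha/\delta)$ and $\sigma^2\le L/\alpha$.

Start from $M^{(m_0)}=4^{-m_0}\alpha I/\sqrt d$. By (6),

$$R(M^{(m_0)}/2)\le C16^{m_0}d/\alpha^2\le\rho_{m_0}$$

for some $m_0=O(\log(d/\alpha))$. Apply Lemma 9 for $m=m_0,\dots,1$, obtaining $M^{(m-1)}$ from $M^{(m)}$. Throughout,

$$R(M^{(m)}/2)\le\rho_m,\qquad M^{(m)}\succeq4^{-m}\alpha I/\sqrt d.$$

Every matrix used has Frobenius norm at most $\alpha+\sum_{m\ge1}4^ms_m\le r\le r_0$. By Lemma 7 and (M1), the number of samples for each estimate is, up to logarithms,

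$$e^{CL}\,\frac{(\rho_m+\alpha^{-2})(16^md+d^2)}{\alpha^2\rho_m^2}\le e^{O(L)}\frac{d^2}{\alpha^2}.$$

Let $M=M^{(0)}$. With the same number of samples, compute $\hat\mu$ within $\sqrt\alpha$ of $\mathbb E[\phi_MY]$. Also compute $\hat W$ within $\sqrt{c_1}$ of $\mathbb E[\phi_MW]$ in Frobenius norm.

By Lemma 6(c), the event $Z=\mu$ contributes $\mu+O(\alpha)$ and $\Gamma-I+\mu\mu^\top+O(\alpha)$ to these two expectations. For the complementary event, Lemma 6(a), (2), (3) and Hölder's inequality give, for unit $v$ and $A$,

$$\big|\mathbb E[1_{Z\ne\mu}\,\phi_M\,v^\top Y]\big|\le C\alpha^{3/4}\rho_0^{1/4}\le C\sqrt\alpha,$$

$$\big|\mathbb E[1_{Z\ne\mu}\,\phi_M\langle A,W\rangle]\big|\le C\sqrt{\alpha\rho_0}=C\sqrt{c_1},$$

where $C$ does not depend on $c_1$.

Thus $\|\hat\mu-\mu\|=O(\sqrt\alpha)$. The matrix $\hat\Gamma=I+\hat W-\hat\mu\hat\mu^\top$ satisfies $\|\hat\Gamma-\Gamma\|_F\le C\sqrt{c_1}+O(\sqrt\alpha)\le1/10$. Undoing the scaling proves the proposition. ∎

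## 4. The thresholds, and proof of Theorem 3

Let $\pi_m=\mathrm{He}_m/\sqrt{m!}$ be the orthonormal Hermite polynomials, and put $K_a(y)=\sum_{m\le a}\pi_m(y)^2$. By Cauchy–Schwarz,

$$K_a(y)=\max\{q(y)^2:\ \deg q\le a,\ \mathbb Eq(h)^2=1\}. \tag{7}$$

We need a classical property of this function, the reciprocal of the Christoffel function.

**Lemma 10.** For all real $y$, $K_{2j}(y)\ge K_{2j}(0)=K_{2j+1}(0)=1/w_j$.

*Proof.* The value at $0$ is $\sum_{m\le j}\binom{2m}m4^{-m}$, which equals $1/w_j$ by induction.

Put $K=K_{2j}$ and $\pi=\pi_{2j+1}$. The Christoffel–Darboux formula gives $K=\pi'^2-\pi\pi''$. The Hermite equation then gives $K'=yK-\pi\pi'$. Summing over the roots $x$ of $\pi$,

$$\frac{K'(y)}{\pi(y)^2}=\sum_x\Big(\frac y{(y-x)^2}-\frac1{y-x}\Big)=\sum_x\frac x{(y-x)^2}.$$

Pairing $x$ with $-x$ shows that this is nonnegative for $y>0$. Since $K$ is even, its minimum is at $0$. ∎

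**Proof of Theorem 3.** We use the hidden-direction construction of [DKS] and a moment calculation in the style of [BBHLS].

By Lemma 10 and continuity, there is $y_0>0$ with $(1-\alpha)K_{2j-1}(y_0)<1$. By (7), the functional

$$q\mapsto\mathbb Eq(h)-(1-\alpha)q(y_0)$$

is positive on the square of every nonzero polynomial of degree at most $2j-1$. By Gaussian quadrature, it agrees up to degree $4j-1$ with a positive measure on $2j$ points. Add mass $1-\alpha$ at $y_0$. We obtain a finitely supported variable $Y$ that matches $4j-1$ moments of $\mathcal N(0,1)$ and has $\Pr[Y=y_0]\ge1-\alpha$.

Let $P_v$ be distributed as $(Y+h)/\sqrt2$ along $v$, and as an independent standard Gaussian on $v^\perp$. It has the required form with $\varepsilon_0=y_0/\sqrt2$. Its density relative to $\mathcal N(0,I)$ is bounded, and equals $1+D_v$, where

$$D_v(x)=\sum_{m\ge4j}b_m\pi_m(v^\top x),\qquad\chi:=\sum b_m^2<\infty.$$

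In $L^2(\mathcal N(0,I))$ we have $|\langle D_v,D_{v'}\rangle|\le\chi\,(v^\top v')^{4j}$. Independent uniform unit vectors satisfy $\mathbb E(v^\top v')^{2m}\le(2m/d)^m$. Therefore

$$\|\mathbb E_vD_v^{\otimes t}\|^2=\mathbb E\langle D_v,D_{v'}\rangle^t\le\big(\chi\,(4jt/d)^{2j}\big)^t. \tag{8}$$

For item 1, take an even $t\asymp d^{\gamma/(2j)}$. Any query $q$ satisfies $\mathbb E_v\langle q,D_v\rangle^t\le\|\mathbb E_vD_v^{\otimes t}\|$. By (8) and Markov's inequality, for large $d$,

$$\Pr_v\big[|\langle q,D_v\rangle|>d^{-j+\gamma}\big]\le4^{-t}.$$

So, with probability $1-2^{-t}$, the oracle may answer $2^t$ queries exactly as it would under $\mathcal N(0,I)$.

For item 2, a monomial of degree at most $t_0$ involves at most $t_0$ samples. The squared ratio of the difference of means to the standard deviation is therefore at most

$$\sum_{t=1}^{t_0}\binom nt\|\mathbb E_vD_v^{\otimes t}\|^2.$$

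By (8), this is $o(1)$ for $n\le d^{2j-\gamma}$ and $t_0\le d^{\gamma/(4j)}$. ∎

## 5. Proof of Theorem 2

Put $a=2j$ and $k=4j$, and fix an even integer $p\ge8a/\gamma$. Until Section 5.5 we assume

$$\|\mu\|\le B,\qquad\|\Delta\|_F\le B,\qquad\text{where }\Delta=\Sigma-I. \tag{9}$$

Constants may now depend on $\alpha,j,\gamma$ and $B$. The parameter $\eta>0$ is always below a sufficiently small such constant.

### 5.1 Slowly varying weights

Write $\bar z=(1,z)\in\mathbb R^{d+1}$. Identify $\mathbb R^d$ with the orthogonal complement of the first basis vector $e_0$. Define the Hermite tensors

$$H_m(x)=\mathbb E_h(x+\mathrm ih)^{\otimes m},\qquad H(x)=\mathbb E_h(\bar x+\mathrm ih)^{\otimes k},\qquad h\sim\mathcal N(0,I_d).$$

We regard $H(x)$ as a symmetric matrix of side $(d+1)^a$. It contains every $H_m(x)$ with $m\le k$. We use two facts, the second for any tensor $U$:

$$H(z+G)=\sum_{S\subseteq[k]}\bar z^{\otimes S}\otimes H_{k-|S|}(G),\qquad \mathbb E\langle U,H_m(G)\rangle^2\le C\|U\|_F^2 . \tag{10}$$

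The first is the binomial expansion, with $\bar z$ placed in the positions $S$. For the second, note that

$$e^{t^\top G-\|t\|^2/2}=e^{t^\top G-t^\top\Sigma t/2}\,e^{t^\top\Delta t/2}.$$

This writes $H_m(G)$ as a sum of boundedly many tensor products of copies of $\Delta$ with one Wick power of $G$. Contracting $U$ with $\Delta$ multiplies its Frobenius norm by at most $B$. The $l$th Wick power has second moment at most $l!\|\Sigma\|^l$ in any unit direction.

Let $f_0(x)=(1+\eta^2\|x\|^2/d)^{-a}$. Call $f$ *admissible* if $0<f\le f_0$ and $\log f$ is $(a+2)\eta$-Lipschitz. For such $f$ put

$$F(z)=\mathbb Ef(z+G),\qquad T=\mathbb E[f(X)H(X)],\qquad T^*=\mathbb E[F(Z)\bar Z^{\otimes k}]\succeq0 .$$

Gaussian concentration for $\log f$ gives $\|f(z+G)-F(z)\|_{L^4}\le C\eta F(z)$. By (G1), every polynomial $q$ of degree at most $k$ then satisfies

$$\big|\mathbb E_z[f(X)q(X)]-F(z)\,\mathbb E_zq(X)\big|\le C\eta F(z)\,\mathbb E_z|q(X)|. \tag{11}$$

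Also, $f\le f_0$ and $\|z\|^2\le2\|z+G\|^2+2\|G\|^2$ give

$$F(z)(d+\|z\|^2)^a\le C(d/\eta^2)^a. \tag{12}$$

**Lemma 11.** If $f$ is admissible, $\rho\ge1$ and $\|T^*\|_p\le\rho$, then

$$\|T-T^*\|_p\le C\rho^{1-1/k},\qquad\|\mathbb E[f(X)^2H(X)^2]\|\le C(d/\eta^2)^a\rho .$$

*Proof.* Let $b\le a$, and let $\Psi(z)$ be positive semidefinite with $\|\Psi(z)\|_F\le F(z)$. We claim that

$$\big\|\mathbb E[(\bar Z\bar Z^\top)^{\otimes b}\otimes\Psi(Z)]\big\|_p\le\rho^{b/a}. \tag{13}$$

Take independent copies $Z_1,\dots,Z_p$, and put $\Xi=\prod_l\bar Z_l^\top\bar Z_{l+1}$ with cyclic indices. The $p$th power of the left side of (13) is

$$\mathbb E\Big[\Xi^b\operatorname{tr}\prod_l\Psi(Z_l)\Big]\le\mathbb E\Big[|\Xi|^b\prod_lF(Z_l)\Big]\le\Big(\mathbb E\Big[\Xi^a\prod_lF(Z_l)\Big]\Big)^{b/a}=\|T^*\|_p^{pb/a}.$$

Here we used Hölder's inequality, $F\le1$, and the fact that $a$ is even. This proves (13).

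Up to permutations of rows and columns, each term that (10) contributes to $T-T^*$ has the form

$$\mathbb E\big[\bar Z^{\otimes b}(\bar Z^{\otimes b'})^\top\otimes\Psi(Z)\big],\qquad b,b'\le a,\quad b+b'<k.$$

Here $\Psi(z)$ is a matrix flattening of $\mathbb E[f(z+G)H_{k-b-b'}(G)]$. By (10) and Cauchy–Schwarz, $\|\Psi(z)\|_F\le CF(z)$.

Use the singular value decomposition to write $\Psi=\Psi_1\Psi_2^\top$ with $\|\Psi_l\Psi_l^\top\|_F=\|\Psi\|_F$. Apply the Schatten–Hölder inequality

$$\|\mathbb EU_1U_2^\top\|_p^2\le\|\mathbb EU_1U_1^\top\|_p\,\|\mathbb EU_2U_2^\top\|_p$$

to $U_1=\bar Z^{\otimes b}\otimes\Psi_1$ and $U_2=\bar Z^{\otimes b'}\otimes\Psi_2$. By (13), the term has norm at most $C\rho^{(b+b')/k}$. This proves the first bound.

For the second bound, fix a unit vector $v\in(\mathbb R^{d+1})^{\otimes a}$. Consider a term of (10) with $b$ copies of $\bar z$ in the rows and $b'$ in the columns. Let $v_z$ be the contraction of $v$ with those $b'$ copies. By (10), the term applied to $v$ has expected squared norm at most

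$$C\|\bar z\|^{2b}(d+1)^{a-b}\|v_z\|^2\le C(d+\|z\|^2)^a\|v_z\|^2.$$

By (G1), inserting $f^2$ multiplies this bound by at most $CF(z)^2$. Now use (12), and note that $\mathbb E[F(Z)\|v_Z\|^2]\le\rho$ by (13). ∎

### 5.2 Making the moment matrix nearly low rank

**Lemma 12.** From $d^{a+\gamma/2}\mathrm{poly}(1/\eta)$ samples, in sample-polynomial time, one can find an admissible $f$ and a matrix $T_0$ with

$$F(\mu)\ge1-C\eta^2,\qquad\|T-T_0\|\le3\eta,\qquad\|T_0\|_F\le\mathrm{poly}(1/\eta).$$

*Proof.* For a polynomial $q$ of degree at most $k$, put

$$N_q(x)=\sum_{m=0}^k\eta^{-2m}\|\nabla^mq(x)\|_F^2 .$$

Comparing successive derivatives in this way is related to the mollifiers of [Ka]. Cauchy–Schwarz gives $\|\nabla N_q\|\le2\eta N_q$. Hence

$$f=\frac{f_0}{1+\sum_{q\in\mathcal Q}N_q}$$

is admissible for every finite set $\mathcal Q$ of such polynomials.

We maintain a bound $\rho\ge\|T^*\|_p$. By (12) we may start with $\mathcal Q=\emptyset$ and $\rho=C(d/\eta^2)^a$. Fix $\theta>0$ with $\theta+(1+\theta)^p-1\le2^{-p}$.

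While $\rho>\eta^{-k-1}$, perform the following round. Using Lemma 11 and (M1), compute a symmetric $\hat T$ with $\|\hat T-T^*\|_p\le\theta\rho$. It suffices to estimate $T$ to operator-norm error $\frac12\theta\rho(d+1)^{-a/p}$, which takes $\tilde O(d^{a+2a/p}\eta^{-2a})$ samples. Add to $\mathcal Q$ the polynomial

$$q(x)=\frac{\langle(\hat T/\rho)^{p-1},H(x)\rangle}{\theta\rho}.$$

Let $f_+,T_+,T_+^*$ be the new objects. Since $f_+|q|\le1$, we have $\operatorname{tr}(T_+\hat T^{p-1})\le\theta\rho^p$. Since $f_+\le f$, we have $0\preceq T_+^*\preceq T^*$. Lemma 11 then gives $\|T_+-T_+^*\|_p\le\theta\rho$.

Apply Jensen's inequality in an eigenbasis of $T_+^*$, and then Hölder's inequality:

$$\operatorname{tr}(T_+^*)^p\le\operatorname{tr}\big(T_+^*(T^*)^{p-1}\big)\le\operatorname{tr}(T_+\hat T^{p-1})+\big((1+\theta)^p-1\big)\rho^p\le(\rho/2)^p .$$

So we may halve $\rho$. The process ends after $O(\log(d/\eta))$ rounds.

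The coefficient tensor of $q$ has Frobenius norm $O(1/\rho)$. Derivatives of $q$ are pairings of lower-order Hermite tensors with slices of this tensor. Thus (9) and (10) give $\mathbb EN_q(\mu+G)\le C\eta^{-2k}\rho^{-2}$. The sum over all rounds is geometric and is $O(\eta^2)$. Also $\mathbb E[1-f_0(\mu+G)]=O(\eta^2)$. Hence $F(\mu)\ge1-C\eta^2$.

At the end, $\|T\|_p\le\mathrm{poly}(1/\eta)$. Estimate $T$ to operator-norm error $\eta$, and obtain $T_0$ by deleting the eigenvalues of modulus at most $2\eta$. At most $(\|T\|_p/\eta)^p$ eigenvalues remain, each of size at most $\mathrm{poly}(1/\eta)$. ∎

Consider the linear map that contracts the first tensor index of $T_0$ with $u\in\mathbb R^d$. Let $V\subseteq\mathbb R^d$ be the span of its singular vectors with singular value above $\eta$. Then $\dim V\le\mathrm{poly}(1/\eta)$. Testing $T$ against $u^{\otimes m}\otimes e_0^{\otimes(k-m)}$ gives

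$$|\mathbb E[f(X)\,\mathrm{He}_m(u^\top X)]|\le4\eta\qquad\text{for unit }u\perp V\text{ and }1\le m\le k. \tag{14}$$

Let $\mathcal S$ be the space of symmetric matrices supported on $V^\perp$. Contracting the first two indices of $T_0$ with $A\in\mathcal S$ gives, in the same way, a subspace $\mathcal U\subseteq\mathcal S$ of dimension at most $\mathrm{poly}(1/\eta)$. Testing against the rank-one matrix $(A\otimes e_0^{\otimes(a-2)})^{\otimes2}$ gives

$$|\mathbb E[f(X)\langle A\otimes A,H_4(X)\rangle]|\le4\eta\qquad\text{for unit }A\in\mathcal S\text{ with }A\perp\mathcal U. \tag{15}$$

### 5.3 The mean, and the covariance in operator norm

The next lemma is the only place where we use $1-\alpha>w_j$. Put $\omega=\eta^{1/k}$.

**Lemma 13.** For every unit $u\perp V$,

$$|u^\top\Delta u|\le C\omega^2,\qquad\mathbb E[F(Z)(u^\top Z)^2]\le C\omega^2,\qquad|u^\top\mu|\le C\omega .$$

*Proof.* Put $x=u^\top X$, $y=u^\top Z$, $s^2=u^\top\Sigma u$ and $\tau=1-s^2$. By (14), every polynomial $q$ of degree at most $k$ with bounded coefficients satisfies

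$$\mathbb E[fq(x)]=\mathbb Ef\cdot\mathbb Eq(h)+O(\eta).$$

In particular, (11) gives $\mathbb E[F(Z)x^k]\le C$.

Take $q_m(x)=\mathbb E_h(x+\mathrm ish)^m$. Then $\mathbb E[q_m(x)\mid Z]=y^m$. Also $\mathbb Eq_m(h)=\tau^{m/2}\mathbb Eh^m$, which is read as $0$ for odd $m$. Since $1/3\le\mathbb Ef=\mathbb EF\le1$, (11) yields

$$\frac{\mathbb E[F(Z)y^m]}{\mathbb EF}=\tau^{m/2}\,\mathbb Eh^m+O(\eta)\qquad(m\le k). \tag{16}$$

The case $m=2$ gives $\tau\ge-C\eta$.

Suppose $\tau>0$. Under the law reweighted by $F/\mathbb EF$, the variable $y/\sqrt\tau$ matches $k$ Gaussian moments within $O(\eta\tau^{-a})$. It also has an atom of mass at least $(1-\alpha)(1-C\eta^2)$.

By (7) and Lemma 10, there is a polynomial $q$ of degree at most $a$ with $\mathbb Eq(h)^2=1$ and $q^2\ge1/w_j$ at that atom. Its coefficients are bounded. Taking the expectation of $q^2$ gives

$$(1-\alpha)(1-C\eta^2)/w_j\le1+C\eta\tau^{-a}.$$

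For small $\eta$, the left side exceeds $1$ by a constant. Hence $\tau\le C\eta^{1/a}=C\omega^2$.

This proves the first claim. The second follows from (16) with $m=2$. The third follows from the second and the atom at $\mu$. ∎

On $V$ we use characteristic functions, as in [CJ, KG], through the following observation.

**(P) Phase recovery.** Let $|m|\le C$. Suppose that at each point $t$ of a grid in $[0,t_1]$ we know a positive multiple of $e^{\mathrm itm}\psi(t)$, where $|\psi(t)-(1-\alpha)|\le1/2$. Since $\alpha<1/2$, we have $|\arg\psi|\le\pi/2-c$. If the grid spacing is a small constant, the phase changes by less than $\pi$ between neighboring points. Adding these changes determines $m$ within $\pi/t_1$.

**Proposition 14.** Under (9), from $d^{a+\gamma/2}\mathrm{poly}(1/\varepsilon)+2^{O(1/\varepsilon^2)}$ samples and in time $\mathrm{poly}(d)2^{\mathrm{poly}(1/\varepsilon)}$, one can find estimates with

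$$\|\hat\mu-\mu\|\le\varepsilon,\qquad\|\hat\Sigma-\Sigma\|\le\varepsilon,\qquad\|\hat\Sigma-I\|_F\le B+1.$$

*Proof.* Take $\omega=c\varepsilon$ and construct $f$ and $V$. Let $\Pi$ be the projection onto $V^\perp$. Let $v$ range over a $1/4$-net of the unit sphere of $V$, of size $2^{O(\dim V)}$.

The characteristic function of $v^\top X$ is

$$e^{\mathrm itv^\top\mu-t^2v^\top\Sigma v/2}\,\psi(t),\qquad|\psi(t)-(1-\alpha)|\le\alpha.$$

Use $2^{O(1/\omega^2)}$ samples. By Hoeffding's inequality, the empirical characteristic function has the same form with $1/2$ in place of the bound $\alpha$, for all $v$ and all grid points $t\le1/\omega$. Then (P) gives $v^\top\mu$ within $O(\omega)$. The modulus at $t=1/\omega$ gives $v^\top\Sigma v$ within $O(\omega^2)$.

Next we estimate $\Pi\Sigma v$. For unit $u\perp V$, write $u^\top X=u^\top Z+u^\top G$. Use Lemma 13 on the first part. Use Gaussian integration by parts and $\|\nabla f\|\le C\eta$ on the second. This gives

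$$\mathbb E[f(X)\,u^\top X\tanh(v^\top X)]=u^\top\Sigma v\;\mathbb E[f(X)\tanh'(v^\top X)]+O(\omega).$$

The last expectation is at least a positive constant, because of the atom at $\mu$. Also $f(x)\|x\|\le\sqrt d/\eta$. So $\tilde O(d)\,\mathrm{poly}(1/\eta)$ samples give every $\Pi\Sigma v$ within $O(\omega)$.

Finally, solve the convex program for $\hat\mu\in V$ and symmetric $\hat\Sigma$ with these constraints:

* $\|\hat\Sigma-I\|_F\le B+1$ and $\|\Pi(\hat\Sigma-I)\Pi\|\le C\omega$;
* for each $v$, the quantities $v^\top\hat\mu$, $v^\top\hat\Sigma v$ and $\Pi\hat\Sigma v$ are within $C\omega$ of our estimates.

By Lemma 13, the pair $(\mu-\Pi\mu,\Sigma)$ is feasible with slack of order $\omega$, and $\|\Pi\mu\|\le C\omega$. By the net property, every solution is within $O(\omega)$ of $(\mu,\Sigma)$ in the stated norms. ∎

### 5.4 The covariance in Frobenius norm

**Proposition 15.** Under (9), one can also achieve $\|\hat\Sigma-\Sigma\|_F\le\varepsilon$, from $d^{a+\gamma/2}\mathrm{poly}(1/\varepsilon)+2^{\mathrm{poly}(1/\varepsilon)}$ samples and in time $\mathrm{poly}(d)2^{\mathrm{poly}(1/\varepsilon)}$.

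*Proof.* It suffices to obtain error $O(\varepsilon)$ for small $\varepsilon$. Replacing $X$ by $(X+h)/\sqrt2$, we may assume $\Sigma\succeq I/2$. Apply Proposition 14, then recenter and whiten. We may now assume

$$\|\mu\|\le\varepsilon_1,\qquad\|\Delta\|\le\varepsilon_1,\qquad\|\Delta\|_F=O(1),$$

with $\varepsilon_1$ chosen below. These transformations change errors only by constant factors.

Construct $f,V,\mathcal U$ afresh with $\eta=\varepsilon^2$. Both subspaces have dimension at most some $D=\mathrm{poly}(1/\varepsilon)$ that does not depend on $\varepsilon_1$. Set $t_1=\sqrt D/\varepsilon$ and $\varepsilon_1=c/t_1^2$.

*Step 1: $\Delta$ is close to $\mathcal U$.* Let $A\in\mathcal S$ be a unit matrix orthogonal to $\mathcal U$, and let $q(x)=x^\top Ax-\operatorname{tr}A$. The Hermite product formula gives

$$q^2=\langle A\otimes A,H_4\rangle+4\langle A^2,H_2\rangle+2 .$$

By (14) and (15), $\mathbb E[fq^2]\le2\mathbb Ef+20\eta$. On the other hand, computing the conditional mean and variance gives

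$$\mathbb E_zq(X)^2\ge(z^\top Az+\langle A,\Delta\rangle)^2+2(1-\varepsilon_1)^2 .$$

By (11) and the atom at $\mu$, we conclude that $|\langle A,\Delta\rangle|=O(\varepsilon)$.

The component of $\Delta$ orthogonal to $\mathcal S$ has Frobenius norm at most $2\varepsilon_1\sqrt D$. Hence $\Delta$ is within $O(\varepsilon)$ of $\mathcal U$.

*Step 2: the coordinates in $\mathcal U$.* It remains to estimate $\langle A,\Delta\rangle$ within $O(1/t_1)$ for each $A$ in an orthonormal basis of $\mathcal U$.

Let $\lambda_l$ be the eigenvalues of $\Sigma^{1/2}A\Sigma^{1/2}$, and let $y_l$ be the coordinates of $\Sigma^{-1/2}z$ in its eigenbasis. Then

$$\mathbb E_ze^{\mathrm itX^\top AX}=\chi_\Sigma(t)\exp\Big(\sum_l\frac{\mathrm it\lambda_ly_l^2}{1-2\mathrm it\lambda_l}\Big),\qquad\chi_\Sigma(t)=\prod_l(1-2\mathrm it\lambda_l)^{-1/2}.$$

The exponential has modulus at most $1$. At $z=\mu$ it equals $1+O(t\varepsilon_1)$.

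By Ostrowski's theorem, the $\lambda_l$ are the eigenvalues of $A$ multiplied by factors in $[1-\varepsilon_1,1+\varepsilon_1]$. The function $-\frac12\log(1-2\mathrm ix)-\mathrm ix$ has derivative of modulus at most $2|x|$. Therefore

$$\chi_\Sigma(t)/\chi_I(t)=\exp\big(\mathrm it\langle A,\Delta\rangle+O(t^2\varepsilon_1)\big).$$

The function $\chi_I$ is known, and $|\chi_I(t)|\ge e^{-t^2}$. So, with $2^{O(t_1^2)}$ samples, the empirical characteristic function of $X^\top AX$ divided by $\chi_I$ satisfies (P) with $m=\langle A,\Delta\rangle$. ∎

### 5.5 Removing assumption (9)

We use the following result [DKLPP, Theorem 1.2]. Fix $\beta\in(0,1/2)$. Suppose we are given a sufficiently large set of $\tilde O_\beta(d^2)$ points, of which at least a $\beta$ fraction are independent samples from $\mathcal N(\mu,\Sigma)$ and the rest are arbitrary. A polynomial-time algorithm then returns disjoint subsets of the points. With probability $0.99$, one subset contains a $1-0.01\beta$ fraction of the Gaussian samples, and its uncentered second moment matrix $\Lambda_0$ satisfies

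$$\|\Lambda_0^{-1/2}\Sigma\Lambda_0^{-1/2}-I\|_F=O_\beta(1).$$

Before applying it, replace by $0$ every point whose norm exceeds a large enough $\mathrm{poly}(\kappa d)$. With high probability no inlier is affected. For $\beta$ small in terms of $\alpha$, the good subset is the only one containing more than half of the points, so we can identify it.

By uniform convergence for halfspaces, for every $v$ at least $49\%$ of the inliers satisfy $|v^\top x|\ge|v^\top\mu|$. Hence $\mu\mu^\top\preceq5\Lambda_0$. After whitening by $\Lambda_0$, assumption (9) holds with a constant $B$. By the truncation, $\lambda_{\min}(\Sigma)\ge1/\mathrm{poly}(\kappa d)$.

A bounded number of eigenvalues may still be very small. To correct them, repeat the following round.

1. Use Propositions 14 and 15 with error $0.01$, and project $\hat\Sigma$ onto the positive semidefinite cone.
2. Form $\Lambda$ by raising the eigenvalues of $\hat\Sigma$ below $1/4$ to $1/4$.
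3. Replace $X$ by $\Lambda^{-1/2}(X-\hat\mu)$.

Suppose $r$ eigenvalues are raised. In the first round, $r\le2B^2$. The new covariance is within Frobenius distance $0.04$ of a matrix whose eigenvalues lie in $[0,1]$, with all but $r$ of them equal to $1$. The new mean has norm at most $0.02$. So $r$ never increases, and (9) continues to hold with a fixed constant.

Moreover, $\Lambda\preceq\Sigma+I/3$. A round therefore changes the least eigenvalue $\lambda$ of the covariance to at least $\lambda/(\lambda+1/3)$. After $O(\log(\kappa d))$ rounds we have $\Sigma\succeq I/3$.

A last call to Proposition 14 now gives $\mathrm{err}_\mu\le\varepsilon$, and a call to Proposition 15 gives $\mathrm{err}_\Sigma\le\varepsilon$. The additive form of the bounds in Theorem 2 follows from $d^{a+\gamma/2}y\le d^{a+\gamma}+y^{O(1)}$ for $y\ge1$, and from $xy\le x^2+y^2$. ∎
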